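\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb{C}}\def\F{\mathbb{F}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}\def\Gm{\mathbb{G}_m}\def\bV{\mathbb{V}}\def\bH{\mathbb{H}}
\def\v{\mathbf{v}}\def\la{{\bm\lambda}}
\def\calQ{\mathcal{Q}}\def\calU{\mathcal{U}}\def\calL{\mathcal{L}}\def\calO{\mathcal{O}}
\def\fa{\mathfrak{a}}\def\ft{\mathfrak{t}}\def\fl{\mathfrak{l}}
\def\fb{\mathfrak{b}}\def\fn{\mathfrak{n}}
\def\GL{{\rm GL}}\def\DT{{\rm DT}}\def\St{{\rm St}}\def\Tr{{\rm Tr}}
\def\Rep{{\rm Rep}}\def\Lie{{\rm Lie}\,}\def\tY{\widetilde{Y}}
\def\git{/\!\!/}

\begin{document}

\title{Orbits of finite reductive groups, Kac polynomials and intersection cohomology}
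\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be any representation of a split connected reductive group $G$. In large characteristic we decompose the permutation character of $G(\F_q)$ on $V(\F_q)$ in terms of the intersection cohomology of Weyl group covers of certain affine quotients. It follows that the number of orbits is a polynomial in $q$ with non-negative integer coefficients when $q$ is congruent to $1$ modulo an explicit integer. For quivers the results hold in every characteristic and for every dimension vector. In particular, every non-zero Kac polynomial is computed by the intersection cohomology of the affine moduli space of the double quiver with coefficients in a local system of rank one.
\end{abstract}

\section{Introduction}

Given a finite quiver $\Gamma$ and a non-zero dimension vector $\v=(v_1,\dots,v_r)$, let $R_\v$ be the permutation character of $\GL_\v(\F_q)$ on $\Rep_{\F_q}(\Gamma,\v)$. Let $\alpha$ be a character of $\F_q^\times$ of order $|\v|=\sum_iv_i$, put $1^\alpha=\prod_i\alpha\circ\det_i$, and let $\calU_\la$ be the unipotent character attached to a multi-partition $\la$ of $\v$. Letellier \cite{L14} proved that the Kac polynomial of $\Gamma$ and the DT-invariant of the double quiver $\overline\Gamma$ are given by
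\begin{equation}\label{letellier}
A_\v(q)=\langle R_\v,1^\alpha\rangle,\qquad \DT_\v(q)=\langle R_\v,1^\alpha\otimes\St\rangle,
\end{equation}
where $\St$ is the Steinberg character. For \emph{indivisible} $\v$ he also expressed $\langle R_\v,1^\alpha\otimes\calU_\la\rangle$ through the intersection cohomology of a singular quiver variety, extending a theorem of Crawley-Boevey and Van den Bergh \cite{CV}.

For arbitrary $\v$, Hausel, Letellier and Rodriguez-Villegas \cite{HLV} realized these polynomials by a Weyl group action on the cohomology of a non-singular quiver variety, and Meinhardt and Reineke \cite{MR} identified $\DT_\v$ with intersection cohomology. In the related problem of tensor products of characters of $\GL_n(\F_q)$, the genericity assumption has been removed for unipotent characters \cite{L13} and for split semisimple characters \cite{Sco}. Less is known for other groups. The theorem of \cite{MR} extends to symmetric quotient stacks \cite{BDIKP} (see also \cite{Hen}), and absolutely indecomposable $G$-bundles are counted in \cite{JY}. The closest work is that of Nam \cite{Nam}. For sums of copies of the adjoint representation and tensor products of generic principal series characters, he writes the multiplicities as sums of the point counts studied in \cite{KNWG}, and he conjectures that their coefficients are non-negative.

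In this paper we decompose the permutation character for any representation of any split reductive group, with no assumption of indivisibility or genericity.

Let $G$ be a split connected reductive group over $\Z$, with split maximal torus $T$, character lattice $\Lambda$ and Weyl group $W$. Let $V$ be a representation of $G$ on a free $\Z$-module of finite rank, and let $R_V$ be the permutation character of $G(\F_q)$ on $V(\F_q)$. Denote by $\Sigma\subset\Lambda$ the set formed by the roots of $G$ and the weights of $V$. A \emph{layer} is a connected component of $\bigcap_{\beta\in\Psi}\ker\beta\subset T$ for some $\Psi\subset\Sigma$. Let $m$ be the least positive integer which kills the torsion of all the groups $\Lambda/\Z\Psi$.

For a layer $X$, let $\Sigma_X$ be the set of elements of $\Sigma$ trivial on $X$, let $\fa_X\subset\ft^*$ be its span, and let $N_X$ be its stabilizer in $W$. The group $G_X=C_G(X)^\circ$ acts on $V_X=V^X$. We write $W_X$ for its Weyl group and $\Phi_X^+$ for a system of positive roots. Over $\C$, the moment map induces a morphism from $Y_X=(V_X\oplus V_X^*)\git G_X$ to $\fa_X/W_X$. We put
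$$
\tY_X=Y_X\times_{\fa_X/W_X}\fa_X
$$
if this morphism is dominant, and $\tY_X=\emptyset$ otherwise. The group $N_X$ acts on $\tY_X$. It also acts on the line spanned by $\prod_{\beta\in\Phi_X^+}\beta$, through a character $\epsilon_X$. For $w\in N_X$ we define
$$
P_X(w;t)=\epsilon_X(w)\sum_i\Tr\big(w,IH^{2i}(\tY_X)\big)\,t^{d_X-i},\qquad d_X=\dim V_X-|\Phi_X^+|-\dim\fa_X .
$$
Finally, let $F_w$ be the Frobenius twisted by $w\in W$, and let $R_w(\theta)$ be the Deligne--Lusztig character attached to a character $\theta$ of $T^{F_w}$. If $X$ is an $F_w$-stable layer, $\theta(X)$ denotes the mean value of $\theta$ on $X^{F_w}$. It is zero or a root of unity.

Our main result is the following.

\begin{theorem}\label{main}
The group $IH^i(\tY_X)$ vanishes if $i$ is odd or $i>2d_X$. For every sufficiently large prime $p$, every power $q$ of $p$ and every pair $(w,\theta)$, we have
\begin{equation}\label{mainfor}
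\langle R_V,R_w(\theta)\rangle=\sum_{X=F_w(X)}\theta(X)\,P_X(w;q).
\end{equation}
These numbers determine the multiplicity of every irreducible character $\rho$:
\begin{equation}\label{allfor}
\langle R_V,\rho\rangle=\frac1{|W|}\sum_{w,\theta}\langle R_V,R_w(\theta)\rangle\,\langle R_w(\theta),\rho\rangle .
\end{equation}
\end{theorem}

For an irreducible character $\chi$ of $W$, put $R_\chi=|W|^{-1}\sum_w\chi(w)R_w(1)$. These functions include the trivial and the Steinberg characters. For products of general linear groups they are the unipotent characters.

\begin{theorem}\label{positivity}
There are characters $c_{\chi,j}$ of representations of $(\Z/m\Z)^\times$, almost all zero, such that $\langle R_V,R_\chi\rangle=\sum_{j\geq0}c_{\chi,j}(q)\,q^j$ for $p$ sufficiently large. In particular, if moreover $q\equiv1\bmod m$, the number of orbits of $G(\F_q)$ on $V(\F_q)$ is given by a polynomial in $q$ with non-negative integer coefficients. The same holds for the number of orbits of a parabolic subgroup and for $\langle R_V,\St\rangle$.
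\end{theorem}

For $G=\GL_n$, Higman \cite{Hig} proved that the number of orbits is polynomial on residue classes. Theorem \ref{positivity} adds positivity, for instance for the number of isomorphism classes of $n$-dimensional (not necessarily associative) algebras or of alternating trilinear forms. The congruence cannot be dropped (see \S\ref{example}).

Now return to quivers. Let $\mu_\v$ be the moment map from $\Rep_\C(\overline\Gamma,\v)$ to the elements of $\mathfrak{gl}_\v$ of total trace zero, and put
$$
Y_\v=\Rep_\C(\overline\Gamma,\v)\git\GL_\v,\qquad d_\v=1+\sum_{i\to j}v_iv_j-\sum_i\frac{v_i(v_i+1)}2,
$$
the first sum being over the arrows of $\Gamma$. Consider the open subset of $Y_\v$ on which each component of $\mu_\v$ has distinct eigenvalues. Ordering these eigenvalues defines a Galois cover of this subset with group $\prod_i\mathfrak S_{v_i}$. Let $\calL_\la$ be the local system attached to the irreducible character $\chi^\la$, and $\calL_{\rm sgn}$ the one attached to the sign.

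\begin{theorem}\label{quiver}
For $(G,V)=(\GL_\v,\Rep(\Gamma,\v))$ we have $m=1$, and Theorems \ref{main} and \ref{positivity} hold for all $q$. Let $\v\neq0$ be arbitrary. If $\mu_\v$ is not dominant, all the multiplicities $\langle R_\v,1^\alpha\otimes\calU_\la\rangle$ vanish. Otherwise
\begin{equation}\label{quivfor}
\langle R_\v,1^\alpha\otimes\calU_\la\rangle=\sum_i\dim IH^{2i}(Y_\v,\calL_{\la'})\,q^{d_\v-i},
\end{equation}
where $\la'$ is the dual multi-partition. As a consequence,
\begin{equation}\label{kacfor}
A_\v(q)=\sum_i\dim IH^{2i}(Y_\v,\calL_{\rm sgn})\,q^{d_\v-i},\qquad
\DT_\v(q)=\sum_i\dim IH^{2i}(Y_\v)\,q^{d_\v-i}.
\end{equation}
\end{theorem}

Formula (\ref{quivfor}) replaces the varieties of \cite{L14}, which exist only for indivisible $\v$, by a single variety which exists for all $\v$. The second identity in (\ref{kacfor}) is the theorem of \cite{MR} for double quivers. The first appears to be new.

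The proof has three steps. M\"obius inversion over the layers, a device also used in \cite{KNWG,Nam}, splits the multiplicity into one term for each layer. A Fourier transform turns each term into the number of points of a Hamiltonian reduction, as in \cite{HLV,L14}. Finally, we identify the cohomology of this reduction with $IH^*(\tY_X)$ by means of a Grothendieck--Springer family. The deformation argument in the last step adapts to orbifolds an idea of Nakajima's appendix to \cite{CV} and of \cite{HV}. The Weyl group acts on the variety $\tY_X$ itself, so that its action is easily carried to positive characteristic. Outside the quiver case we give no explicit bound on $p$, and we do not treat the tensor products of several characters considered in \cite{Nam}.

\section{Multiplicities and layers}

We fix a prime $\ell$ and an isomorphism of $\kappa=\overline\Q_\ell$ with $\C$. Cohomology has coefficients in $\kappa$, and intersection cohomology starts in degree $0$.

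\subsection{Layers}

Let $\K$ be an algebraically closed field whose characteristic does not divide $m$. The components of $\bigcap_{\beta\in\Psi}\ker\beta$ are indexed by the homomorphisms from $(\Q\Psi\cap\Lambda)/\Z\Psi$ to the $m$-th roots of unity. Identifying these roots of unity in $\K$ and in $\C$ therefore identifies the layers over the two fields. This identification respects inclusions and the action of $W$. It also respects the action $X\mapsto X^a$ of $(\Z/m\Z)^\times$ which raises the homomorphisms to the power $a$. We have $\Sigma_{X^a}=\Sigma_X$. By the choice of $m$, a subset of $\Sigma$ has the same rank in $\Lambda\otimes\K$ as in $\Lambda$.

A layer $X$ is a coset of the torus $Z_X=(\bigcap_{\beta\in\Sigma_X}\ker\beta)^\circ$. The group $G_X$ is generated by $T$ and the root subgroups with roots in $\Sigma_X$, and $V_X$ is the sum of the weight spaces with weights in $\Sigma_X$. Thus $Z_X$, $G_X$ and $V_X$ are defined over $\Z$ and depend only on $\Sigma_X$. The torus $Z_X$ is central in $G_X$ and acts trivially on $V_X$.

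\begin{lemma}\label{layers}
(i) Each $t\in T$ lies in a smallest layer $X_t$, and $C_G(t)^\circ=G_{X_t}$, $V^t=V_{X_t}$.

(ii) Let $X$ be a layer and $s\in\ft$. There is a unique layer $X_s\supseteq X$ with $\Sigma_{X_s}=\{\beta\in\Sigma_X\mid d\beta(s)=0\}$. For $X'\supseteq X$ we have $s\in\Lie Z_{X'}$ if and only if $X'\supseteq X_s$.
\end{lemma}

\begin{proof}
For (i), take the component through $t$ of the intersection of those kernels which contain $t$.

For (ii), the map $X'\mapsto\Sigma_{X'}$ is an order-reversing bijection from the layers containing $X$ to the subsets $\Psi\subset\Sigma_X$ such that $\Psi=\Sigma_X\cap\Q\Psi$. Its inverse sends $\Psi$ to $X\cdot(\bigcap_{\beta\in\Psi}\ker\beta)^\circ$. Since ranks do not drop in $\Lambda\otimes\K$, the subset in the statement is of this kind, and $\Lie Z_{X'}$ is the common kernel of the $d\beta$ with $\beta\in\Sigma_{X'}$.
\end{proof}

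\subsection{Deligne--Lusztig multiplicities}

Let $q$ be a power of a prime $p\nmid m$, let $\K=\overline\F_q$, and let $F$ be the split Frobenius. Choose representatives $\dot w\in N_G(T)(\Z)$ and put $F_w=\dot w\circ F$ on $G$, $V$, $\mathfrak g$ and their duals. By Lang's theorem $(G,V,F_w)$ is isomorphic to $(G,V,F)$, and we regard $R_V$ and $R_w(\theta)$ as functions on $G^{F_w}$. Note that $F_w(X)=w(X^q)$.

If $w\in N_X$, then $F_w$ preserves $G_X$, $V_X$ and $Z_X$. Denote by $Q_T^{G_X}$ the Green function for $F_w$, and put
$$
f_X=\frac1{|G_X^{F_w}|}\sum_uQ_T^{G_X}(u)\,q^{\dim V_X^u},
$$
where $u$ runs over the unipotent elements of $G_X^{F_w}$. We define numbers $g_X$, depending also on $w$ and $q$, by the triangular system
\begin{equation}\label{mobius}
f_X=\sum_{X'\supseteq X,\ w\in N_{X'}}g_{X'} .
\end{equation}

\begin{proposition}\label{mult}
We have $\displaystyle\langle R_V,R_w(\theta)\rangle=\sum_{X=F_w(X)}\theta(X)\,|Z_X^{F_w}|\,g_X$.
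\end{proposition}

\begin{proof}
For an element with Jordan decomposition $su$, the character formula \cite[Theorem 4.2]{DL} reads
$$
R_w(\theta)(su)=\frac1{|C_G(s)^{\circ F_w}|}\sum_{h\in G^{F_w},\ h^{-1}sh\in T}Q_{hTh^{-1}}^{C_G(s)^\circ}(u)\,\theta(h^{-1}sh).
$$
We have $R_V(su)=q^{\dim(V^s)^u}$. The inner product is an integer, so complex conjugation may be omitted from its definition. Substituting $t=h^{-1}sh$ and using Lemma \ref{layers}(i), we find
$$
\langle R_V,R_w(\theta)\rangle=\sum_{t\in T^{F_w}}\theta(t)f_{X_t}.
$$
A layer $X$ through $t\in T^{F_w}$ equals $tZ_X$, so it is $F_w$-stable if and only if $w\in N_X$. Hence $f_{X_t}$ is the sum of the $g_X$ over the $F_w$-stable layers through $t$. It remains to exchange the two sums and to note that $X^{F_w}$ is a coset of $Z_X^{F_w}$, by Lang's theorem.
\end{proof}

\begin{proposition}\label{uniform}
Formula (\ref{allfor}) holds.
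\end{proposition}

\begin{proof}
The function $R_V(h)=q^{\dim V^h}$ is constant on geometric conjugacy classes. By a theorem of Geck \cite[\S2.7]{GM}, the characteristic function of the rational points of an $F$-stable conjugacy class is a linear combination of Deligne--Lusztig characters. So $R_V$ equals its orthogonal projection on their span. This projection is $|W|^{-1}\sum_{w,\theta}\langle R_V,R_w(\theta)\rangle R_w(\theta)$, see \cite[12.12]{DM}.
\end{proof}

\subsection{Example: pairs of binary sextics}\label{example}

Let $G={\rm PGL}_2$ and let $V$ be the sum of two copies of ${\rm Sym}^6\otimes\det^{-3}$, so that $m=6$. Assume $p\geq7$ and let $e=\pm1$ be the residue of $q$ modulo $3$. The fixed space of an element has dimension $14$ for the identity, $6$ for elements of order $2$ or $3$, and $2$ otherwise. By Burnside's formula the number of orbits is
\begin{align*}
&\frac{q^{13}}{q^2-1}+q+\frac{(q-4-e)q^2+(2+e)q^6}{2(q-1)}+\frac{(q-2+e)q^2+(2-e)q^6}{2(q+1)}\\
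&\qquad=q^{11}+q^9+q^7+3q^5+e\,q^4+3q^3+(1+e)q^2+q .
\end{align*}
The coefficients are characters of $(\Z/6\Z)^\times$, as in Theorem \ref{positivity}, and one of them is negative when $e=-1$.

\section{Cohomological interpretation of multiplicities}

In this section $\K$ is $\C$ or $\overline\F_p$ with $p$ sufficiently large. We shall enlarge the bound on $p$ finitely many times, in a way which depends only on $(G,V)$.

\subsection{Hamiltonian reductions}\label{reductions}

Fix a layer $X$. We drop it from the notation and put $L=G_X$, $E=V_X$, $\bar L=L/Z_X$ and $\bar T=T/Z_X$. Let $\bar B\supset\bar T$ be a Borel subgroup of $\bar L$, with Lie algebra $\bar\fb$ and nilradical $\fn$. Then $\fa$ is the dual of $\Lie\bar T$, which we regard as the $\bar T$-fixed part of $\bar\fl^*$, and $d=\dim E-\dim\bar B$. The moment map is
$$
\mu:E\oplus E^*\to\bar\fl^*,\qquad\mu(v,\phi)(y)=\phi(yv).
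$$
The image of its differential at $x$ is the annihilator of $\{y\in\bar\fl\mid yx=0\}$. The same is true with $\bar\fb$ in place of $\bar\fl$.

Call $\xi\in\fa$ \emph{generic} if it vanishes on no coroot of $L$ and lies in no proper subspace of $\fa$ spanned by a (possibly empty) subset of $\Sigma_X$. The generic elements form a dense open $N_X$-stable subset $U\subset\fa$. Put
$$
\calQ=\mu^{-1}(U)\git\bar T\longrightarrow U,
$$
and let $\calQ_\xi=\mu^{-1}(\xi)\git\bar T$ be the fibre over $\xi$. The group $N_X$ acts on $\calQ$ through the elements $\dot w$.

\begin{lemma}\label{free}
For $\xi\in U$, the points of $\mu^{-1}(\xi)$ have finite stabilizer in $\bar L$, and $\mu$ is smooth at these points. The affine variety $\calQ_\xi$ is a geometric quotient. It is empty or rationally smooth of pure dimension $2d$.
\end{lemma}

\begin{proof}
The stabilizer of $(v,\phi)\in\mu^{-1}(\xi)$ lies in the centralizer $\bar T$ of $\xi$. Decomposing $v$ into weight vectors gives $\xi=\sum_\beta\phi(v_\beta)\beta$. As $\xi$ is generic, the weights with $v_\beta\neq0$ span $\fa$. So the stabilizer is a finite group scheme killed by $m$, hence reduced, and $\mu$ is smooth at $(v,\phi)$. Thus $\calQ_\xi$ is the quotient of a smooth affine variety of dimension $2\dim E-\dim\bar L$ by a torus acting with finite stabilizers, and it has finite quotient singularities.
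\end{proof}

Until the end of \S\ref{reductions} we take $\K=\C$. By the lemma, $\calQ$ is non-empty if and only if $\mu$ is dominant, that is, if and only if $\tY\neq\emptyset$. We assume that this is the case. Since $\bar\fl^*\times_{\fa/W_X}U=\bar L/\bar T\times U$, the variety $\calQ$ is the inverse image of $U$ in $\tY$. It is dense, because $\tY$ is finite and flat over the irreducible variety $Y$.

We now construct a partial resolution of $\tY$. Put
$$
\bV=\{(x,h\bar B)\in(E\oplus E^*)\times\bar L/\bar B\ \mid\ h^{-1}\mu(x)\in\fn^\perp\},
$$
and let $\tau:\bV\to\fa$ send $(x,h\bar B)$ to the class of $h^{-1}\mu(x)$ in $\fn^\perp/\bar\fb^\perp=\fa$. Choose an ample equivariant line bundle $\calO(1)$ on $\bar L/\bar B$ such that $\bar T$ acts on its fibre at $\bar B$ by a character $\nu\in U$. This is possible because the characters of ample line bundles are Zariski dense in $\fa$. Let $M=\bV^{ss}\git\bar L$ be the GIT quotient for this linearization. It comes with a projective morphism $\pi:M\to\tY$ over $\fa$.

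\begin{proposition}\label{resolution}
(i) Locally in the classical topology, $\tau:M\to\fa$ is a projection $(\Delta/A)\times\Delta'\to\Delta'$, where $\Delta$ is a ball of dimension $2d$ with a linear action of a finite group $A$.

(ii) The map $\pi$ is an isomorphism over $\calQ$, and $\calQ$ is dense in $M$.

(iii) We have $R\pi_*\kappa={\rm IC}_{\tY}$.
\end{proposition}

\begin{proof}
(i) We first show that semistable points have finite stabilizers. It is enough to consider orbits which are closed in $\bV^{ss}$, and these have reductive stabilizers. If such a stabilizer is infinite, then after conjugation we get a semistable point $(x,\bar B)$ fixed by a non-trivial cocharacter of $\bar T$. The weights occurring in $x$ then span a proper subspace $\fa'\subset\fa$. The subtorus annihilated by $\fa'$ fixes $(x,\bar B)$, so by semistability it acts trivially on the fibre of $\calO(1)$. This means that $\nu\in\fa'$, which contradicts $\nu\in U$.

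Let $\mu_{\bar B}:E\oplus E^*\to\bar\fb^*$ be the moment map of $\bar B$. We have $\bV=\bar L\times^{\bar B}\mu_{\bar B}^{-1}((\bar\fb/\fn)^*)$, and $\mu_{\bar B}$ is smooth at the points with finite stabilizer in $\bar B$. Hence $\tau$ is smooth on $\bV^{ss}$, of relative dimension $2d+\dim\bar L$. By Luna's slice theorem, $M$ is locally the quotient of a smooth slice by a finite group. On this slice $\tau$ is an invariant submersion, and linearizing the action gives (i).

(ii) For $\xi\in U$, the unipotent radical of $\bar B$ acts simply transitively on $\xi+\bar\fb^\perp$. Therefore $\tau^{-1}(U)=\bar L\times^{\bar T}\mu^{-1}(U)$ inside $\bV$. By Lemma \ref{free}, the orbits in a fibre of $\tau$ over $U$ all have finite stabilizers, so they are closed in $\bV$. On such an orbit a power of $\calO(1)$ has a nowhere vanishing invariant section. A power of this section extends to $\bV$ by ampleness, and the extension can be made invariant by reductivity. So all of $\tau^{-1}(U)$ is semistable, and its quotient is $\calQ$. Density holds because $\tau$ is open by (i).

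(iii) By (i), $M$ is rationally smooth. The decomposition theorem \cite[6.2.5]{BBD} and (ii) give $R\pi_*\kappa={\rm IC}_{\tY}\oplus\mathcal K$ with $\mathcal K|_\calQ=0$. Let $\xi_0\in\fa$ and choose a line $D$ through $\xi_0$ which meets $U$. By (i), the constant sheaf on $\tau^{-1}(D)$ has no vanishing cycles at $\xi_0$. By proper base change, the same holds for the restriction of $\mathcal K$ to the inverse image of $D$. This restriction is supported on finitely many fibres, so its nearby cycles are zero as well. Hence $\mathcal K$ vanishes over $\xi_0$, and so $\mathcal K=0$.
\end{proof}

The homotheties of $E\oplus E^*$ define actions of $\Gm$ on $M$ and on $\tY$, of weight $2$ on $\fa$. The action on the affine variety $\tY$ contracts it to a point $o$. Let $M^c=\pi^{-1}(o)$, a projective variety.

\begin{theorem}\label{restriction}
For every $\xi\in U$, the restriction maps from $H^*(M)=IH^*(\tY)$ to $H^*(M^c)$ and to $H^*(\calQ_\xi)$ are isomorphisms. In particular, $H^*(\calQ_\xi)$ is pure, and $IH^i(\tY)=0$ for $i>2d$.
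\end{theorem}

\begin{proof}
The hypercohomology of an equivariant complex on an affine variety contracted by $\Gm$ is its stalk at the fixed point \cite{Spr}. Applying this to $R\pi_*\kappa$, we find that the inverse image in $M$ of any non-empty closed $\Gm$-stable subset of $\tY$ has the same cohomology as $M^c$. If $\fa=0$, then $M=\calQ_\xi$ and we are done. Otherwise $\xi\neq0$. Put $M'=\tau^{-1}(\C\xi)$ and $M_0=\tau^{-1}(0)$ in $M$. The restriction maps
$$
H^i(M)\to H^i(M')\to H^i(M_0)\to H^i(M^c)
$$
are isomorphisms. These groups are pure of weight $i$, as $M$ is rationally smooth and $M^c$ is projective.

The action $(v,\phi)\mapsto(v,z\phi)$ of $\Gm$ has weight $1$ on $\fa$, so it identifies $M'\setminus M_0$ with $\calQ_\xi\times\Gm$. By Proposition \ref{resolution}(i), the Thom class of $0\in\C\xi$ pulls back to a Thom class of $M_0\subset M'$. We get a Gysin sequence
$$
\cdots\to H^{i-2}(M_0)\to H^i(M')\to H^i(\calQ_\xi\times\Gm)\to H^{i-1}(M_0)\to\cdots .
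$$
Every class on $M_0$ extends to $M'$, and the Gysin map multiplies this extension by a class pulled back from $H^2(\C\xi)=0$. So the Gysin map is zero. It follows that $H^*(M')$ injects into $H^*(\calQ_\xi\times\Gm)$, and that $2\dim H^*(\calQ_\xi)=2\dim H^*(M')$.

Since $\calQ_\xi$ is rationally smooth, the K\"unneth summand $H^{i-1}(\calQ_\xi)\otimes H^1(\Gm)$ has weights at least $i+1$. The map from $H^i(M')$ to this summand is therefore zero. Hence $H^*(M')\to H^*(\calQ_\xi)$ is injective, and it is bijective by the count of dimensions. The vanishing holds because $\calQ_\xi$ is affine of dimension $2d$.
\end{proof}

In particular $H^i(M)$ embeds in $H^i(\calQ)$. Its image $K^i$ is the image of $IH^i(\tY)$, so it is an $N_X$-submodule isomorphic to $IH^i(\tY)$.

\subsection{Fourier transforms, Green functions}

Here $\K=\overline\F_p$. As $p$ is large, the exponential is an equivariant bijection from the nilpotent elements of $\mathfrak g$ to the unipotent elements of $G$. It is compatible with $F$, with the subgroups $G_X$ and with the action on $V$, so that $V^{\exp n}=\ker n$. We also identify $\fl$ with $\fl^*$ by a non-degenerate invariant form.

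Let $w\in N_X$, let $\xi\in U$ be fixed by $F_w$, and let $\psi$ be a non-trivial additive character of $\F_q$. We use the following theorem of Kazhdan \cite{Kaz}, in the form given by Letellier \cite[Theorem 7.3.3]{L05}. If $y\in\fl^{F_w}$ has Jordan decomposition $s+n$, then
\begin{equation}\label{kazhdan}
\sum_{\eta\in L^{F_w}\xi}\psi(\eta(y))=\frac{\epsilon_X(w)\,q^{|\Phi_X^+|}}{|C_L(s)^{\circ F_w}|}\sum_{h\in L^{F_w},\ h^{-1}s\in\ft}Q_{hTh^{-1}}^{C_L(s)^\circ}(\exp n)\,\psi(\xi(h^{-1}s)).
\end{equation}
The sign is usually written $(-1)^{{\rm rk}L-{\rm rk}T}$, with $\F_q$-ranks taken for $F_w$. To compare the two, write $w=w_1w_2$ with $w_1\in W_X$ and $w_2\Phi_X^+=\Phi_X^+$. Then both signs equal $\det w_1$.

\begin{proposition}\label{count}
We have $|\calQ_\xi^{F_w}|=\epsilon_X(w)\,q^d\,|Z_X^{F_w}|\,g_X$.
\end{proposition}

\begin{proof}
For $\eta\in(\fl^*)^{F_w}$, orthogonality of additive characters gives
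$$
|\mu^{-1}(\eta)^{F_w}|=q^{-\dim L}\sum_{y,v,\phi}\psi\big(\eta(y)-\phi(yv)\big)=q^{\dim E-\dim L}\sum_{y\in\fl^{F_w}}q^{\dim\ker(y|E)}\,\psi(\eta(y)).
$$
Sum this over the orbit $L^{F_w}\xi$, which has $|L^{F_w}|/|T^{F_w}|$ elements, and insert (\ref{kazhdan}). For $s\in\ft^{F_w}$, the connected centralizer of $s$ in $L$ is $G_{X_s}$, and the kernel of $s+n$ on $E$ is the fixed space of $\exp n$ on $V_{X_s}$. As in the proof of Proposition \ref{mult}, we obtain
$$
\frac{|\mu^{-1}(\xi)^{F_w}|}{|T^{F_w}|}=\epsilon_X(w)\,q^{\dim E-\dim L+|\Phi_X^+|}\sum_{s\in\ft^{F_w}}\psi(\xi(s))\,f_{X_s}.
$$
By (\ref{mobius}) and Lemma \ref{layers}(ii), the last sum equals
$$
\sum_{X'\supseteq X,\ w\in N_{X'}}g_{X'}\sum_{s\in(\Lie Z_{X'})^{F_w}}\psi(\xi(s)).
$$
The form $\xi$ vanishes on $\Lie Z_X$. Being generic, it does not vanish on $\Lie Z_{X'}$ for $X'\supsetneq X$. So only the term $q^{\dim X}g_X$ remains, and $|\mu^{-1}(\xi)^{F_w}|=\epsilon_X(w)q^d|T^{F_w}|g_X$.

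Finally, an $F_w$-stable $\bar T$-orbit in $\mu^{-1}(\xi)$ is a torsor under a torus isogenous to $\bar T$. It therefore has $|\bar T^{F_w}|=|T^{F_w}|/|Z_X^{F_w}|$ rational points.
\end{proof}

\begin{lemma}\label{rational}
Fix $p$ and take $w=1$. As $q$ runs over the powers of $p$, the number $g_X$ is given by a rational function of $q$.
\end{lemma}

\begin{proof}
It is enough to prove this for $f_X$. Since $\dim V_X^u$ is constant on each geometric unipotent class $C$ of $L$, we need only consider the sums $\sum_{u\in C^F}Q_T^L(u)$.

We use the Lusztig--Shoji algorithm for the split group $L$, see \cite[\S24]{Lus} and \cite[\S2]{Geck}. It provides functions $\varphi_\chi$, indexed by the irreducible characters of $W_X$, with the following properties. Each $\varphi_\chi$ is supported on the class $C_\chi$ given by the Springer correspondence. The almost characters of $L$ restrict to the unipotent elements as $R_\chi=\sum_{\chi'}a_{\chi',\chi}\varphi_{\chi'}$. The coefficients $a_{\chi',\chi}$ and the sums $\sum_u\varphi_{\chi'}(u)\varphi_\chi(u)$ are given by rational functions of $q$.

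The almost character of the trivial character is the constant function $1$. So the characteristic function of $C^F$ is $\sum_{C_\chi=C}a_{\chi,1}\varphi_\chi$. Pairing it with $Q_T^L=\sum_\chi\chi(1)R_\chi$ gives the result.
\end{proof}

\subsection{Multiplicities and intersection cohomology}

\begin{theorem}\label{local}
The odd intersection cohomology of $\tY_X$ vanishes. For $p$ sufficiently large, every power $q$ of $p$ and every $w\in N_X$, we have
\begin{equation}\label{localfor}
|Z_X^{F_w}|\,g_X=P_X(w;q).
\end{equation}
\end{theorem}

\begin{proof}
If $\tY=\emptyset$, then $\mu^{-1}(U)$ is empty over $\Q$, hence in large characteristic. Both sides are then zero by Proposition \ref{count}. (The existence of a generic $\xi$ fixed by $F_w$ is shown below.) Assume now that $\tY\neq\emptyset$.

The varieties $M$, $M^c$ and $\calQ$, their inclusions and the action of $N_X$ on $\calQ$ are defined over $\Q$. We spread them out over $\Z[1/n\ell]$ for some $n$. Taking invariants under a torus commutes with base change, so the fibres of $\calQ\to U$ are the varieties $\calQ_\xi$ in characteristic $p$ too.

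We apply Deligne's generic base change theorem \cite[Th.\ finitude, 1.9]{SGA} to the structure maps of $M$, $M^c$ and $\calQ$, and to $\calQ\to U$. Over a dense open subset of the base, the higher direct images of $\kappa$ are lisse and commute with base change. So the conclusions of \S\ref{reductions} carry over as follows. There is a dense open subscheme $U'\subset U$ such that, over $\overline\F_p$ with $p$ large:
\begin{itemize}
\item[(a)] the restriction maps $H^i(M)\to H^i(M^c)$ and $H^i(M)\to H^i(\calQ_\xi)$ are isomorphisms for all $\xi\in U'(\overline\F_p)$;
\item[(b)] the image $K^i$ of $H^i(M)$ in $H^i(\calQ)$ is an $N_X$-submodule isomorphic to the module $IH^i(\tY)$ of the complex variety.
\end{itemize}
The complement of $U'$ in $\fa$ lies in a hypersurface whose degree is independent of $p$. Once $p$ exceeds this degree, $U'$ meets the $\F_q$-form $\fa^{F_w}$ for all $q$ and all $w\in N_X$.

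Choose $\xi\in U'$ fixed by $F_w$. The isomorphism $K^i\to H^i(\calQ_\xi)$ commutes with $F_w^*$. The trace formula and Poincar\'e duality on the rationally smooth variety $\calQ_\xi$ give
\begin{equation}\label{trace}
|\calQ_\xi^{F_w}|=q^{2d}\sum_i(-1)^i\,\Tr\big(w\circ(F^*)^{-1},K^i\big),
\end{equation}
where $w$ acts on cohomology by $(w^{-1})^*$.

Take first $w=1$ and $\xi\in U'(\F_p)$. By \cite{WeilII}, the weights of $H^i(M^c)$ are at most $i$ and those of $H^i(\calQ_\xi)$ are at least $i$. So by (a), the eigenvalues of the Frobenius of $\F_p$ on $K^i$ have absolute value $p^{i/2}$. By Proposition \ref{count} and Lemma \ref{rational}, the left side of (\ref{trace}) is a rational function of $q=p^k$. It takes integer values for all $k\geq1$, so it is a polynomial. The sequences $k\mapsto z^k$ are linearly independent, and eigenvalues in different degrees cannot cancel. Every eigenvalue is therefore an integral power of $p$. Hence $K^i=0$ for odd $i$, and the only eigenvalue on $K^{2i}$ is $p^i$.

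Now let $w$ be arbitrary. It commutes with $F$, so (\ref{trace}) and (b) give
$$
|\calQ_\xi^{F_w}|=\sum_i\Tr\big(w,IH^{2i}(\tY)\big)\,q^{2d-i}.
$$
Comparing with Proposition \ref{count}, we get (\ref{localfor}).
\end{proof}

Theorem \ref{main} follows from Propositions \ref{mult} and \ref{uniform} together with Theorems \ref{restriction} and \ref{local}.

\begin{proof}[Proof of Theorem \ref{positivity}]
Regard $\epsilon_X$ as the line spanned by $\prod_{\beta\in\Phi_X^+}\beta$, which does not depend on the choice of positive roots. For $j\geq0$ put
$$
\bH^j=\bigoplus_X\epsilon_X\otimes IH^{2(d_X-j)}(\tY_X),
$$
the sum being over all layers. An element $w\in W$ maps the summand of $X$ to that of $w(X)$ by transport of structure. An element $a\in(\Z/m\Z)^\times$ maps it identically to the summand of $X^a$, which is the same space because $\Sigma_{X^a}=\Sigma_X$. The two actions commute, and $(w,q)$ preserves the summand of $X$ exactly when $F_w(X)=X$. Formula (\ref{mainfor}) with $\theta=1$ thus reads
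$$
\langle R_V,R_w(1)\rangle=\sum_j\Tr\big((w,q),\bH^j\big)\,q^j .
$$
We take for $c_{\chi,j}$ the character of $(\Z/m\Z)^\times$ on the multiplicity space of $\chi$ in $\bH^j$.

The number of orbits of a standard parabolic subgroup $P$, with Weyl group $W_P$, is $\langle R_V,{\rm Ind}_P^G1\rangle$. The remaining assertions follow from the identities ${\rm Ind}_P^G1=\sum_\chi\langle\chi,1\rangle_{W_P}R_\chi$ and $\St=R_{\rm sgn}$.
\end{proof}

The character $\epsilon_X$ restricts to the sign on $W_X$, and $IH^*(\tY_X)^{W_X}=IH^*(Y_X)$ when $\tY_X\neq\emptyset$. Taking the sign-isotypic part of $\bH^j$, we deduce the following.

\begin{corollary}\label{steinberg}
For $p$ sufficiently large and $q\equiv1\bmod m$, we have
$$
\langle R_V,\St\rangle=\sum_X\sum_i\dim\big(IH^{2i}(Y_X)\otimes\epsilon_X\otimes{\rm sgn}\big)^{{\rm Stab}_W(X)}\,q^{d_X-i},
$$
where $X$ runs over representatives of the $W$-orbits of layers with $\tY_X\neq\emptyset$.
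\end{corollary}

By \cite{BDIKP}, for these layers $IH^*(Y_X)$ is, up to a shift, the BPS cohomology of the stack $[(V_X\oplus V_X^*)/G_X]$. So the corollary extends the link (\ref{letellier}) between the Steinberg character and DT-invariants to all pairs $(G,V)$.

\subsection{Kac polynomials and DT-invariants}

\begin{proof}[Proof of Theorem \ref{quiver}]
Let $G=\GL_\v$ and $V=\Rep(\Gamma,\v)$, and index the coordinates of $T$ by a set $J$ with $|\v|$ elements. Every element of $\Sigma$ has the form $t_a/t_b$ with $a,b\in J$. Hence $m=1$, and each layer is the subtorus of elements which are constant on the blocks of some partition of $J$. In particular Proposition \ref{mult} holds for all $q$.

For $w\in N_X$, the group $G_X^{F_w}$ is a product of general linear groups over extensions of $\F_q$. Its unipotent classes are indexed by tuples of partitions, and their sizes and the Green functions are polynomials in $q$ which do not depend on $p$. The space $V_X^u$ is a sum of spaces of maps intertwining two unipotent matrices, so its dimension depends only on these partitions. Thus $|Z_X^{F_w}|\,g_X$ is a rational function of $q$ which does not depend on $p$. As (\ref{localfor}) holds for infinitely many $q$, it holds for all $q$. So do Theorems \ref{main} and \ref{positivity}.

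Let $\theta_w$ be the character $t\mapsto\alpha(\prod_{a\in J}t_a)$ of $T^{F_w}$. We have
$$
1^\alpha\otimes\calU_\la=\frac1{|W|}\sum_w\chi^\la(w)R_w(\theta_w).
$$
If $X$ is $F_w$-stable, then $w$ permutes its blocks. A cycle of $k$ blocks of size $b$ contributes a factor $\F_{q^k}^\times$ to $X^{F_w}$. On this factor $\theta_w$ is the composite of the norm with $\alpha^b$, which is trivial only when $b=|\v|$. Hence $\theta_w(X)=0$ unless $X$ is the torus $Z$ of scalars, and $\theta_w(Z)=1$.

If $Z$ is not a layer, a torus larger than $Z$ is central and acts trivially. Then $\mu_\v$ is not dominant, and the sum (\ref{mainfor}) is zero. If $Z$ is a layer, we have $Y_Z=Y_\v$, $d_Z=d_\v$, $N_Z=W_Z=W$ and $\epsilon_Z={\rm sgn}$, and (\ref{mainfor}) gives
$$
\langle R_\v,1^\alpha\otimes\calU_\la\rangle=\frac1{|W|}\sum_w\chi^\la(w)P_Z(w;q).
$$
This is zero if $\mu_\v$ is not dominant. Otherwise $\tY_Z\to Y_\v$ is finite, and it is generically the cover which defines the local systems $\calL_\la$. Therefore
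$$
IH^*(\tY_Z)=\bigoplus_\la\chi^\la\otimes IH^*(Y_\v,\calL_\la).
$$
Since $\chi^\la\otimes{\rm sgn}=\chi^{\la'}$, we obtain (\ref{quivfor}). Taking for $\calU_\la$ the trivial and the Steinberg character, and using (\ref{letellier}), we get (\ref{kacfor}) for infinitely many $q$, hence as identities of polynomials.
\end{proof}

\begin{remark}
The smallest divisible example with dominant moment map is the quiver with one loop and $\v=2$. Here $d_\v=2$, $Y_\v=\C^5$ and $\tY_Z\simeq\C^2\times\{z^2=b^2-ac\}$. The intersection cohomology of this cone has dimension one in degrees $0$ and $2$. The involution $z\mapsto-z$ exchanges the two rulings of the quadric, so it acts by $-1$ in degree $2$. Formula (\ref{kacfor}) gives $A_2(q)=q$ and $\DT_2(q)=q^2$.
\end{remark}

\end{document}
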